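\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\tB}{\widetilde{\mathbf{B}}}
\newcommand{\Kh}{\widehat{K}_\infty}
\newcommand{\la}{\mathrm{la}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
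\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title[Locally analytic descent for perfectoid Lie extensions]{Locally analytic descent on the Fargues--Fontaine curve of an arbitrary perfectoid Lie extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any complete real valued field over $\Q_p$ and let $K_\infty/K$ be a $p$-adic Lie extension. We show that if $\Kh$ is perfectoid, then every equivariant vector bundle on its Fargues--Fontaine curve descends canonically to a locally analytic vector bundle, with a uniform radius of analyticity. Porat proved descent when $K$ is finite over $\Q_p$ and $K_\infty$ contains an unramified twist of the cyclotomic extension. We also show that perfectoidness is necessary, and that descent can fail for a continuous action of $\Z_p$ on a perfectoid field which does not come from a Galois extension. The proof replaces the Tate--Sen axioms by an elementary description of the ramification of Lie extensions of arbitrary valued fields.
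\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The action of a Galois group on a perfectoid object is continuous, but in general it has no derivative. The decompletion theorems of Sen and of Cherbonnier--Colmez say that one can pass, without losing information, to a smaller object on which the Lie algebra does act. Porat \cite{Por22} gave a geometric form to this principle. Let $K_\infty/K$ be a Galois extension whose group $\Gamma$ is a $p$-adic Lie group and whose completion is perfectoid, and let $\X=\X(\Kh)$ be the Fargues--Fontaine curve. A $\Gamma$-equivariant vector bundle $\tE$ on $\X$ has a subsheaf $\tE^{\la}$ of locally analytic sections. Theorem A of \cite{Por22} says that $\tE\mapsto\tE^{\la}$ is an equivalence onto the category of locally analytic vector bundles, under two assumptions: $K$ is finite over $\Q_p$, and $K_\infty$ contains an unramified twist of the cyclotomic extension.

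Neither assumption is needed to formulate the theorem. Our main result is that neither is needed for it to hold. From now on $K$ is \emph{any} field over $\Q_p$ which is complete for a real valuation extending the $p$-adic one. Its residue field and value group are arbitrary, and its extensions may have defect.

\medskip
\noindent\textbf{Theorem A.} \emph{Let $K_\infty/K$ be a $p$-adic Lie extension such that $\Kh$ is perfectoid. Then $\tE\mapsto\tE^{\la}$ and $\mathcal{E}\mapsto\OO_\X\otimes_{\OO_\X^{\la}}\mathcal{E}$ are mutually inverse equivalences between $\Gamma$-equivariant vector bundles and locally analytic vector bundles on $\X$. Moreover, the sections of $\tE$ on a closed annulus have no higher locally analytic vectors.}
\medskip

The descent is effective. Let $\Gamma_n$ be the standard filtration of $\Gamma$. For $n$ larger than a constant attached to the tower, a basis which is fixed by $\Gamma_n$ modulo $p$ can be corrected to a $\Gamma_{n+h}$-analytic basis. Here $h$ depends only on $p$, $\dim\Gamma$ and the annulus (Theorem \ref{thm:basis}).

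Theorem A applies to all infinitely ramified Lie extensions of $p$-adic fields, and to perfectoid Lie extensions of fields with imperfect residue field. It also applies to the residue field at any rank one point of a perfectoid Lie tower of rigid spaces, such as the modular or Lubin--Tate tower.

Two hypotheses remain: the completion is perfectoid, and the action is a Galois action. Our second result shows that neither can be dropped. Let $\C$ be the completed algebraic closure of $K$. When $\Kh$ is perfectoid, $\Gamma$-equivariant bundles on $\X$ are the same as $G_K$-equivariant bundles on $\X(\C)$ \cite[Chapitre 9]{FF}. In the latter form the descent problem makes sense for every $K_\infty$.

\medskip
\noindent\textbf{Theorem B.} \emph{$(i)$ If $\Kh$ is not perfectoid, there is a finite dimensional $\Q_p$-representation $V$ of $G_K$ such that $\C\otimes V$ is not spanned by its $\Gal(\overline K/K_\infty)$-invariants. In particular $\OO_{\X(\C)}\otimes V$ does not descend.}

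\emph{$(ii)$ There are a perfectoid field $F$ over $\C_p$, a continuous $\C_p$-linear action of $\Z_p$ on $F$, and an equivariant bundle $\tE$ of rank $2$ on $\X(F)$ which is not generated by $\tE^{\la}$.}
\medskip

Let us compare this with earlier work. For a $p$-adic field $K$ and a general Lie extension, descent at the point $x_\infty\in\X$ is due to Berger and Colmez \cite{BC}. The vanishing of higher locally analytic vectors at $x_\infty$ and on its infinitesimal neighbourhoods is proved by Gao, Porat and Poyeton \cite{GPP}, following Pan \cite{Pan}. On the whole curve the cyclotomic hypothesis was expected to matter. Poyeton \cite{Poy} states that integral descent fails for the anticyclotomic tower, and \cite[\S1.1]{GPP} expects the Robba ring to have higher locally analytic vectors in the absence of the cyclotomic tower. Wei \cite{Wei} has since constructed an overconvergent lift of the anticyclotomic field of norms, which contradicts an input of \cite{Poy}. Finally, it matters that $K$ is a field: Qiu and Yu \cite{QY} give a perfectoid torsor over a rigid space for which locally analytic decompletion fails.

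We now describe the proof of Theorem A. The rings of functions on $\X$ are not algebras over $K_\infty$, but modulo $p$ they look like $K_\infty$. To express this, attach to a valued module $M$ the module
\[
\gr M=\bigoplus_{t\in\R}M_{\geq t}/M_{\geq t+1},\qquad M_{\geq t}=\{x:v(x)\geq t\}.
\]
The transition maps make it a module over a ring $\Lambda$, see \S2.1. We show that acyclicity can be read off from $\gr M$.

\medskip
\noindent\textbf{Theorem C.} \emph{Suppose $\Kh$ is perfectoid and let $s\geq1$. There are integers $n_0$, depending on the tower, and $h$, depending only on $p$, $\dim\Gamma$ and $s$, with the following property. Let $n\geq n_0$ and let $M$ be a $\Q_p$-Banach representation of $\Gamma_n$, whose topology is given by an invariant valuation with $v(x)+1\leq v(px)\leq v(x)+s$. Suppose that the $\Lambda[\Gamma_n]$-module $\gr M$ is a direct sum of copies of $\gr K_\infty$. Then}

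\emph{$(i)$ $\mathrm{R}^i_{\la}(M)=0$ for $i\geq1$;}

\emph{$(ii)$ for every $x\in M$ there is a $\Gamma_{n+h}$-analytic $x'\in M$ with}
\[
v(x-x')\geq\inf_{g\in\Gamma_n}v(gx-x)-\tfrac12 .
\]

To prove Theorem C we need a substitute for the cyclotomic subextension. We find one in each of the abelian layers $\Gamma_n/\Gamma_{2n}$. On such a layer the depth of ramification is, up to a bounded error, a maximum of affine functions. Where one of these functions dominates, the layer splits into a part with almost integral normalized traces and a part which is almost unramified, with exponentially small errors. The splittings of different layers need not be compatible. However, the errors are summable, and this reduces the cohomology of $\gr K_\infty$ to a computation in a single layer.

Several ingredients have a history. Normalized traces are due to Tate \cite{Tate}, and He \cite{He} constructed them for certain towers over general valued fields. The study of a Lie extension through its abelian layers goes back to Sen \cite{Sen}. The depth, and its growth in cyclic towers of discretely valued fields, are due to Hyodo \cite{Hyodo}. Weighted Mahler expansions are dual to the norms of \cite{ST}. Their use in decompletion modulo $p$ comes from Berger--Rozensztajn \cite{BR} and Porat \cite{Por24}.

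\subsection{Structure of the article}
In \S2 we set up valued modules and spaces of locally analytic functions. The ramification theory is in \S3. We prove Theorem C in \S4 and deduce Theorem A in \S5. Theorem B is proved in \S6.

\subsection{Notations and conventions}
The valuation of $\overline K$ is normalized by $v(p)=1$. We put $d=\dim\Gamma$ and fix a sufficiently small uniform open subgroup $\Gamma_0\subset\Gamma$, acting trivially on $K_\infty\cap K(\zeta_{p^2})$, with ordered basis $\gamma_1,\dots,\gamma_d$. We set $\Gamma_n=\Gamma_0^{p^n}$ and $K_n=K_\infty^{\Gamma_n}$. For uniform groups we refer to \cite{DDMS}. By Lazard \cite{Laz}, the $\F_p$-cohomology of a uniform group $U$ is the exterior algebra on $\mathrm{Hom}(U,\F_p)$. Thus $U$ has cohomological dimension $\dim U$, and restriction $H^i(U,\F_p)\to H^i(U^p,\F_p)$ is zero for $i\geq1$.

Actions and cohomology are continuous. Constants in $O(\cdot)$ depend only on $p$, $d$ and the cohomological degree. For $S\subset\{1,\dots,d\}$ we write $1_S\in\Z^d$ for its indicator vector, $1_i=1_{\{i\}}$, and $\one=(1,\dots,1)$.

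\section{Valued modules and locally analytic vectors}

In this section we explain how the higher locally analytic vectors of $M$ are controlled by $\gr M$.

\subsection{Valued modules}
A \emph{valued module} is a $\Z_p$-module $M$ with a function $v:M\to\R\cup\{\infty\}$, infinite only at $0$, such that $v(x+y)\geq\min(v(x),v(y))$ and $v(cx)\geq v(c)+v(x)$ for $c\in\Z_p$. Groups acting on $M$ are assumed to preserve $v$. Let
\[
\Lambda=\F_p[u^\eps:\eps\in\R_{\geq0}]/(u^1).
\]
Then $\gr M$ is a $\Lambda$-module, with $u^\eps$ induced by the inclusions $M_{\geq t}\subset M_{\geq t-\eps}$. It does not change when $M$ is completed. If a profinite group $G$ acts on $M$, then $\gr M$ is a discrete $\Lambda[G]$-module.

An additive map $f$ has \emph{loss} $\leq\eps$ if $v(f(x))\geq v(x)-\eps$ for all $x$. It then induces a $\Lambda$-linear map $f_\eps$ on $\gr$, from degree $t$ to degree $t-\eps$. This is compatible with sums and compositions, and $\mathrm{id}_\eps=u^\eps$. The valuation of a cochain is the infimum of the valuations of its values.

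\begin{lem}\label{lem:deform}
Let $M$ be complete, $i\geq1$ and $\eps<1$. If $u^\eps H^i(G,\gr M)=0$, then every $i$-cocycle $z$ with values in $M$ is the coboundary $\partial y$ of a cochain with $v(y)\geq v(z)-\eps$.
\end{lem}

\begin{proof}
Let $t=v(z)$. The image of $z$ in $M_{\geq t-\eps}/M_{\geq t+1-\eps}$ is the coboundary of a locally constant cochain. Lifting it, we find $y_0$ with $v(y_0)\geq t-\eps$ and $v(z-\partial y_0)\geq t+1-\eps$. Repeat with $z-\partial y_0$ and sum the resulting series.
\end{proof}

\subsection{Weighted Mahler expansions}
Let $U$ be a uniform group with ordered basis $g_1,\dots,g_d$, acting on a complete valued module $M$. For $\lambda\in\R_{>0}^d$, let $\CC^\lambda(U,M)$ be the module of functions
\[
f(g_1^{x_1}\cdots g_d^{x_d})=\sum_{\nu\in\N^d}\binom{x}{\nu}f_\nu,\qquad f_\nu\in M,\quad v(f_\nu)-\lambda\cdot\nu\to\infty .
\]
It is complete for $v_\lambda(f)=\min_\nu(v(f_\nu)-\lambda\cdot\nu)$. We let $U$ act on functions by $(gf)(x)=g(f(g^{-1}x))$.

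Let $W_\lambda$ be the free $\Lambda$-module with basis $(e_\nu)_{\nu\in\N^d}$ and commuting operators
\[
g_i^{-1}e_\nu=e_\nu+u^{\lambda_i}e_{\nu-1_i},
\]
the last term being zero if $\nu_i=0$. If $p^k\lambda_i\geq1$ then $g_i^{p^k}$ acts trivially. So $W_\lambda$ is a $U$-module as soon as $U/U^{p^k}$ is abelian for a large enough $k$.

\begin{lem}\label{lem:mahler}
There is an integer $m(\lambda)$ such that if $[U,U]\subset U^{p^{m(\lambda)}}$, then $U$ acts continuously on $\CC^\lambda(U,M)$, preserves $v_\lambda$, and
\[
\gr\CC^\lambda(U,M)\cong\gr M\otimes_\Lambda W_\lambda
\]
as $\Lambda[U]$-modules.
\end{lem}

\begin{proof}
Put $b_i=g_i-1$ and $b^\nu=b_1^{\nu_1}\cdots b_d^{\nu_d}$, so that $\Z_p[[U]]=\prod_\nu\Z_pb^\nu$. A function $f$ as above extends to a continuous linear map on $\Z_p[[U]]$ with $f(b^\nu)=f_\nu$.

Give $p$ the weight $1$ and $b_i$ the weight $\lambda_i$. Let $J_t$ be the closed span of the words in $p,b_1,\dots,b_d$ of weight $\geq t$. These ideals tend to $0$, and $J_tJ_{t'}\subset J_{t+t'}$. By the binomial formula, $g^{p^m}-1\in J_{t_m}$ for all $g\in U$, where $t_m\to\infty$ depends only on $\lambda$. So for $m(\lambda)$ large we have $b_ib_j-b_jb_i\in J_{\lambda_i+\lambda_j+1}$. A word of weight $t$ is then congruent modulo $J_{t+1}$ to the corresponding ordered word. By iteration, every element of $J_t$ has the form $\sum c_\nu b^\nu$ with $v(c_\nu)+\lambda\cdot\nu\geq t$. Hence
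\begin{equation}\label{eq:J}
v(f(J_t))\geq v_\lambda(f)+t .
\end{equation}
In particular $v((gf)_\nu)\geq v_\lambda(f)+\lambda\cdot\nu$. Enlarge $m(\lambda)$ so that this also holds for $2\lambda$. Then the translates of a finite Mahler sum lie in $\CC^\lambda(U,M)$. By density $U$ acts on this module and preserves $v_\lambda$. Continuity follows from \eqref{eq:J} and the continuity of the action on $M$.

Finally $(g_i^{-1}f)_\nu=g_i^{-1}(f_\nu+f(b_ib^\nu))$ and $b_ib^\nu\equiv b^{\nu+1_i}$ modulo $J_{\lambda\cdot\nu+1}$. So on $\gr$ the element $g_i^{-1}$ acts by $(f_\nu)\mapsto(g_i^{-1}(f_\nu+f_{\nu+1_i}))$. This is the stated action, under $f\mapsto\sum f_\nu\otimes e_\nu$.
\end{proof}

\subsection{Higher locally analytic vectors}
The group $\Gamma_n/\Gamma_{2n}$ is abelian, and free over $\Z/p^n$ on the $\gamma_i^{p^n}$. For $a\in\Z^d\cap[n,2n]^d$, let $\Gamma_a$ be the group between $\Gamma_{2n}$ and $\Gamma_n$ corresponding to the subgroup generated by the $\gamma_i^{p^{a_i}}$, and let $K_a$ be its fixed field. The lattice $\bigoplus p^{a_i}\Z_p\log\gamma_i$ is a powerful Lie algebra, so $\Gamma_a$ is uniform with ordered basis $g_i=\gamma_i^{p^{a_i}}$. We always use this basis.

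For a Banach representation $M$, let $\CC^{\an}(\Gamma_n,M)$ be the space of convergent power series in the coordinates $\Gamma_n\cong\Z_p^d$. As in \cite[\S2.3]{Por22},
\[
\mathrm{R}^i_{\la}(M)=\varinjlim_nH^i(\Gamma_n,\CC^{\an}(\Gamma_n,M)).
\]

\begin{lem}\label{lem:cofinal}
Suppose $v(px)\leq v(x)+s$ on $M$, and let $\lambda\in(0,1]^d$. Let $l\geq0$ satisfy $p^l\min\lambda_i\geq s$. If $n'<\min a_i$ and $n''\geq\max a_i+l$, restriction gives continuous maps
\[
\CC^{\an}(\Gamma_{n'},M)\to\CC^\lambda(\Gamma_a,M)\to\CC^{\an}(\Gamma_{n''},M).
\]
\end{lem}

\begin{proof}
A monomial of multidegree $\nu$ on $\Gamma_{n'}$ restricts to an integer multiple of $p^{|\nu|}x^\nu$, and $x^\nu$ is an integral combination of the $\binom{x}{\nu'}$ with $\nu'\leq\nu$. This gives the first map. The coefficients of the polynomial $\binom{p^lx}{j}$ have valuation at least $-\sum_{q>l}\lfloor j/p^q\rfloor\geq-j/p^l$. This gives the second.
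\end{proof}

\section{The depth of a $p$-adic Lie extension}

In this section we describe the ramification of the layers $K_{2n}/K_n$. The extensions considered lie between $K$ and $\overline K$.

\subsection{Depth}
For a finite extension $E'/E$ put
\[
\dd(E'/E)=\inf_{y\in E'^\times}\bigl(v(\Tr_{E'/E}y)-v(y)\bigr),\qquad\delta(E'/E)=v([E':E])-\dd(E'/E).
\]
Both numbers are nonnegative. The depth $\dd(E'/E)$ is the infimum of $-v(\alpha)$ over the elements $\alpha$ of trace $1$. The number $\delta(E'/E)$ is the least loss of the normalized trace $\Tr/[E':E]$. Both are additive in towers: one inequality comes from composing traces, and the other from multiplying elements of trace $1$.

\begin{lem}\label{lem:perf}
If $E'/E$ is finite Galois and $\widehat{E'}$ is perfectoid, then $\dd(E'/E)=0$.
\end{lem}

\begin{proof}
The Galois group acts faithfully on the tilt, because Fontaine's map $\theta$ is equivariant and surjective. So there is $\beta$ in the tilt with $\sum_gg\beta=1$. As $n\to\infty$, the valuation of $(\beta^{1/p^n})^\sharp$ tends to $0$ and its trace is eventually a unit. Approximate it by an element of $E'$.
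\end{proof}

We shall use the theorem of Ax \cite{Ax}. If $\beta\in\overline K$ and $v(\sigma\beta-\beta)\geq t$ for all $\sigma\in G_E$, there is $b\in E$ with $v(\beta-b)\geq t-p/(p-1)^2\geq t-2$. In particular $\C^{G_E}=\widehat E$.

\subsection{Cyclic towers}
Let $E_m/E_0$ be cyclic of degree $p^m$ with generator $\gamma$, and suppose $\zeta_{p^2}\in E_0$. Let $E_j$ be the subextension of degree $p^j$. Put
\[
\dd_j=\dd(E_j/E_{j-1}),\qquad\delta_j=1-\dd_j,\qquad D_j=\dd(E_j/E_0)=\dd_1+\dots+\dd_j .
\]
Write $E_j=E_{j-1}(y)$ with $y^p\in E_{j-1}$, and let $f=\sum_{0\leq i<p}c_iy^i$ with $c_i\in E_{j-1}$. Then $c_i$ is the normalized trace of $y^{-i}f$, so
\begin{equation}\label{eq:orth}
v(c_iy^i)\geq v(f)-\delta_j .
\end{equation}
Consequently the element $\phi(f)=\sum c_i^py^{ip}$ of $E_{j-1}$ satisfies
\begin{equation}\label{eq:frob}
v(f^p-\phi(f))\geq pv(f)+1-p\delta_j .
\end{equation}

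\begin{lem}\label{lem:growth}
(i) If $\dd_{j+1}<1/2$, then $D_j\leq\dd_{j+1}$.

(ii) If $\delta(E_{j+k}/E_j)>2$, then $D_j\leq k$.

(iii) If $\delta_j<1/(p+1)$, then $\delta_{j+1}\leq\delta_j/p$.
\end{lem}

\begin{proof}
We treat (i) and (ii) together, with $k=1$ in (i). Let $\eta$ be slightly larger than $\dd(E_{j+k}/E_j)$. Choose $\alpha\in E_{j+k}$ of trace $1$ over $E_j$ with $v(\alpha)\geq-\eta$. Put $\sigma=\gamma^{p^j}$, and write $\sum_{i<p^k}\sigma^i-p^k=(\sigma-1)\rho$ with $\rho\in\Z[\sigma]$. The element $\beta=(\gamma-1)\rho\alpha$ has $v(\beta)\geq-\eta$ and satisfies
\[
\sum_{i<p^j}\gamma^i\beta=1-p^k\alpha,\qquad(\sigma-1)\beta=-p^k(\gamma-1)\alpha .
\]
We claim there is $b\in E_j$ with $v(b-\beta)>0$. In (i) take $b=\Tr_{E_{j+1}/E_j}(\alpha\beta)$. Then $b-\beta=\sum_i\sigma^i(\alpha)(\sigma^i\beta-\beta)$ has valuation $\geq1-2\eta>0$. In (ii), Ax's theorem gives $v(b-\beta)\geq k-\eta-2>0$. In both cases $\Tr_{E_j/E_0}b$ is a unit and $v(b)\geq-\eta$. Hence $D_j\leq\eta$, which proves (i) and (ii).

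For (iii), write $E_{j+1}=E_{j-1}(z)$ with $z^{p^2}\in E_{j-1}$, and take $y=z^p$. Let $f=\sum_{i<p}f_iz^i$ be nonzero, with $f_i\in E_j$, and put $t=\min v(f_iz^i)$. By \eqref{eq:frob},
\[
v\Bigl(f^p-\sum_i\phi(f_i)y^i\Bigr)\geq pt+1-p\delta_j>pt+\delta_j ,
\]
and $\min v(\phi(f_i)y^i)=pt$. By \eqref{eq:orth} the sum has valuation $\leq pt+\delta_j$. So $v(f)\leq t+\delta_j/p\leq v(f_0)+\delta_j/p$. Since $f_0$ is the normalized trace of $f$, we are done.
\end{proof}

Thus a cyclic tower is almost unramified up to some level, and has almost integral normalized traces after it.

\begin{prop}\label{prop:cyclic}
There is $j_0\in[0,m]$ such that $\dd_j<1/2$ exactly for $j\leq j_0$. For all $j$ we have $\dd_j\leq2^{j-j_0}$ and $\delta_j=O(2^{j_0-j})$.
\end{prop}

\begin{proof}
If $\dd_j\geq1/2$ then $D_j\geq1/2$, so $\dd_{j+1}\geq1/2$ by Lemma \ref{lem:growth}(i). This defines $j_0$. For $1\leq j\leq j_0$ the same statement gives $D_{j-1}\leq D_j/2$ and $D_j\leq2\dd_j<1$. Hence $\dd_j\leq D_j\leq2^{j-j_0}$. For $j>j_0$ the bound on $\dd_j$ is trivial.

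Put $k=2p+3$ and $j_1=j_0+2k+1$. The bound on $\delta_j$ is trivial for $j\leq j_1+k$, so suppose $m>j_1+k$. Then $D_{j_1}>k$, so $\delta(E_{j_1+k}/E_{j_1})\leq2$ by Lemma \ref{lem:growth}(ii). One of these $k$ steps has $\delta_j<1/(p+1)$. From there on $\delta_j$ is at least halved at each step, by Lemma \ref{lem:growth}(iii).
\end{proof}

\begin{cor}\label{cor:cyclic}
(i) $D_j=\max(0,D_m-m+j)+O(1)$.

(ii) If $\dd(E_m/E_0)\leq B$, then $\dd(E_{m-k}/E_0)=O(4^B2^{-k})$.

(iii) If $\delta(E_m/E_0)\leq B$, then $\delta(E_m/E_k)=O(4^B2^{-k})$.
\end{cor}

\begin{proof}
Summing the bounds gives $D_j=\max(0,j-j_0)+O(1)$, hence (i). In (ii) we have $m-j_0\leq2B$, and in (iii) we have $j_0\leq2B$. Now sum the bounds again.
\end{proof}

We also need a sharp form of Tate's estimates. Put $T=\gamma-1$ and $\theta_j=1/(p^{j-1}(p-1))$. Let $R_j:E_m\to E_j$ be the normalized trace.

\begin{lem}\label{lem:tate}
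Suppose $\delta(E_m/E_0)\leq\eta$, and let $1\leq j\leq m$. Then $R_j$ has loss $\leq\eta$, and:

(i) $v(Tf)\geq v(f)+\theta_j(1-p^2\eta)$ for $f\in E_j$.

(ii) There is an operator $Q_j\in\Q[\gamma]$ on $E_m$, of loss $\leq\theta_{j+1}+(p^2+1)\eta$, such that $TQ_j=1-R_j$ and $R_jQ_j=0$.
\end{lem}

\begin{proof}
The first assertion follows from the additivity of $\delta$. Let $\tau_j$ be the infimum of $v(Tf)-v(f)$ on $E_j^\times$. For (i) it suffices to prove $\tau_j\geq p^{1-j}(\theta_1-p\eta)$, and we may assume $p\eta<\theta_1\leq1$. For $j=1$ use \eqref{eq:orth} and $v(\zeta_p-1)=\theta_1$. For $j>1$, \eqref{eq:frob} shows that $(Tf)^p$, $T(f^p)$ and $T\phi(f)$ agree modulo elements of valuation $\geq pv(f)+1-p\eta$. Hence $p\tau_j\geq\min(\tau_{j-1},1-p\eta)$, and we conclude by induction.

On $(R_i-R_{i-1})E_m\subset E_i$ the ring $\Z[\gamma]$ acts through $\Z[\zeta_{p^i}]$, where $T^{1/\theta_i}$ is $p$ times a unit. By (i), $T$ is invertible there, and its inverse has loss at most
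\[
1-(1/\theta_i-1)\,\theta_i(1-p^2\eta)\leq\theta_i+p^2\eta .
\]
Take $Q_j=\sum_{i>j}T^{-1}(R_i-R_{i-1})$.
\end{proof}

\subsection{Lie towers}

\begin{prop}\label{prop:split}
Suppose $\zeta_{p^2}\in K$. There is $n_1$ such that for each $n\geq n_1$ there is a subset $S\subset\{1,\dots,d\}$ with the following property. If $k,m\geq0$, $k+m\leq n$ and $a=n\one+k1_S$, then
\[
\delta(K_{a+m1_S}/K_a)=O(2^{-k}),\qquad\dd(K_{a+m\one}/K_{a+m1_S})=O(2^{-k}).
\]
\end{prop}

\begin{proof}
For $b\in\Z^d\cap[n,2n]^d$ put $f(b)=\dd(K_b/K_0)$. When a single coordinate of $b$ varies, the fields $K_b$ form a cyclic tower. Applying Corollary \ref{cor:cyclic}(i) to each coordinate in turn, we get $B=O(1)$ such that
\begin{equation}\label{eq:trop}
\bigl|f(b)-\max_S\ell_S(b)\bigr|\leq B,\qquad\ell_S(b)=f(n\one+n1_S)+\sum_{i\in S}(b_i-2n).
\end{equation}
The function $P_n(t)=\max_S\ell_S(t\one)$ is convex on $[n,2n]$, with slopes in $\{0,\dots,d\}$.

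We first show that these slopes stabilize. Fix a positive integer $w\geq20B$ with $w=O(1)$, and put $\sigma(t)=\dd(K_{t+w}/K_t)/w$. If $[t,t+w]\subset[n,2n]$, then $\sigma(t)$ is within $1/10$ of the mean slope of $P_n$ on this interval. For $t\geq2w$, let $q_t$ be the left slope of $P_t$ at $t+w$. By convexity
\[
\sigma(t)-\tfrac1{10}\leq q_t\leq\sigma(t+w)+\tfrac1{10}.
\]
The integers $q_t$ therefore satisfy $q_t\leq q_{t+w}\leq d$. So for all large multiples $t$ of $w$, the number $q_t$ is a constant $q$ and $|\sigma(t)-q|\leq1/10$.

Now let $n$ be large. Consider the first and the last interval $[t,t+w]\subset[n,2n]$ with $w\mid t$. On both, the mean slope of $P_n$ is within $1/5$ of $q$. By convexity and integrality, $P_n$ has slope $q$ between them. So there is an $S$ with $P_n(t)=\ell_S(t\one)$ on $[n+2w,2n-2w]$, and hence $P_n(t)=\ell_S(t\one)+O(1)$ on $[n,2n]$. For any $S'$, the function $\ell_S-\ell_{S'}$ is nondecreasing in $b_i$ for $i\in S$, and nonincreasing in $b_i$ for $i\notin S$. By \eqref{eq:trop} we obtain
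\begin{equation}\label{eq:region}
f(b)=\ell_S(b)+O(1)\quad\text{whenever }b_i\geq b_j\text{ for all }i\in S,\ j\notin S.
\end{equation}

Go from $a$ to $a+m1_S$ by raising one coordinate at a time by $m$. Each segment, prolonged backwards by $k$ steps, lies in the region \eqref{eq:region}. Since $\ell_S$ has slope $1$ along it, the prolonged cyclic extension has $\delta=O(1)$. By Corollary \ref{cor:cyclic}(iii), the segment itself has $\delta=O(2^{-k})$.

In the same way go from $a+m1_S$ to $a+m\one$. Each segment, prolonged forwards by $k$ steps, lies in the region \eqref{eq:region}, and $\ell_S$ is constant along it. By Corollary \ref{cor:cyclic}(ii), the segment has depth $O(2^{-k})$. We conclude by additivity.
\end{proof}

\section{Acyclicity of locally analytic vectors}

In this section we prove Theorem C. In \S\S4.1--4.3 we assume $\zeta_{p^2}\in K$. For $n\geq n_1$ and $k+m\leq n$, the \emph{layer $(n,k,m)$} means the data
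\[
U=\Gamma_a,\qquad E=K_{a+m1_S},\qquad E'=K_{a+m\one},\qquad A=\Gal(E/K_a)\cong(\Z/p^m)^S
\]
of Proposition \ref{prop:split}. We have $\Gamma_{n+k}\subset U\subset\Gamma_n$ and $K_{n+m}\subset E'$. Fix $\eta=O(2^{-k})$, independent of $n$ and $m$, which is strictly larger than $\delta(E/K_a)$ and $\dd(E'/E)$. For $j\in S$, Lemma \ref{lem:tate} applies with this $\eta$ to the cyclic extension $E/E^{g_j}$.

\subsection{Inflation}

\begin{lem}\label{lem:HS}
Let $Y$ be a discrete $\Lambda[G]$-module, and let $N_0\supset\dots\supset N_i$ be open normal subgroups of the profinite group $G$. Suppose that the maps
\[
u^\eps\,\mathrm{res}:H^j(N_q,Y)\to H^j(N_{q+1},Y)
\]
vanish for $0\leq q<i$ and $1\leq j\leq i$. Then for $\xi\in H^i(G,Y)$, the class $u^{i\eps}\xi$ is inflated from $H^i(G/N_i,Y^{N_i})$. If $\xi|_{N_0}=0$, the hypothesis is needed only for $j<i$.
\end{lem}

\begin{proof}
Let $F_q^\bullet$ be the Hochschild--Serre filtration of $H^i(G,Y)$ for $N_q$. The morphism from the spectral sequence of $N_q$ to that of $N_{q+1}$, multiplied by $u^\eps$, is zero on $E_2^{q,i-q}$. Thus $u^\eps F_q^q\subset F_{q+1}^{q+1}$ for $q<i$, and $F_i^i$ is the image of inflation. If $\xi|_{N_0}=0$, then $\xi\in F_0^1\subset F_1^1$ already.
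\end{proof}

Let $G\subset\Gamma_0$ be open, and let $V$ be a discrete $\Lambda[G]$-module which is free over $\Lambda$. Let $N\subset G$ be an open normal subgroup acting trivially on $V$, with fixed field $L$. A class in $H^i(G,\gr K_\infty\otimes_\Lambda V)$ is \emph{defined over $L$} if it comes from $H^i(G/N,\gr L\otimes_\Lambda V)$.

\begin{lem}\label{lem:etale}
In a layer, suppose that $U$ acts on $V$ through $A$. If $\xi\in H^i(U,\gr K_\infty\otimes V)$ is defined over $E'$, then $u^{(i+1)\eta}\xi$ is defined over $E$.
\end{lem}

\begin{proof}
Put $N=\Gal(E'/E)$ and $Y=\gr E'\otimes V$. Choose $\alpha\in E'$ of trace $1$ over $E$ with $v(\alpha)\geq-\eta$. Multiplication by $\alpha$ gives an endomorphism $\alpha_\eta$ of $Y$ with $\sum_{g\in N}g\alpha_\eta g^{-1}=u^\eta$. Hence $u^\eta$ kills $H^j(N,Y)$ for $j\geq1$, and maps $Y^N$ into $\Tr(Y)\subset\gr E\otimes V$. Apply Lemma \ref{lem:HS} to $\Gal(E'/K_a)$ with all $N_q=N$.
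\end{proof}

\subsection{Uniform reduction to a finite level}
We say that $\xi\in H^i(\Gamma_n,\gr K_\infty)$ is \emph{trivial at level $N\geq n$} if either $i=0$ and $\xi\in\gr K_N$, or $i\geq1$ and $\xi|_{\Gamma_N}=0$. Every class is trivial at some level. The next result bounds this level uniformly, up to a small error.

\begin{prop}\label{prop:uniform}
For each $i\geq0$ there is $c_i=O(1)$ such that for $n\geq n_1$, $l\geq1$ and $\xi\in H^i(\Gamma_n,\gr K_\infty)$, the class $u^{c_i/l}\xi$ is trivial at level $n+l$.
\end{prop}

\begin{proof}
We use induction on $i$.

\textbf{Claim.} If $l\geq40(i+1)$ and $\xi$ is trivial at level $n+l$, then $u^{O(1/l)}\xi$ is trivial at level $n+\lfloor9l/10\rfloor$.

The claim implies the proposition. Start from any level at which $\xi$ is trivial, and apply the claim until the level is at most $n+l$. The exponents of $u$ are bounded by the terms of a geometric series with sum $O(1/l)$. For $l<40(i+1)$, use $u^1=0$.

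To prove the claim, put
\[
N=n+l,\quad n'=N-\lfloor l/4\rfloor,\quad k=\Bigl\lfloor\frac{l}{20(i+1)}\Bigr\rfloor,\quad m=\lfloor l/4\rfloor+(i+1)k .
\]
Then $1\leq k\leq m$ and $k+m\leq n'$, so the layer $(n',k,m)$ is defined. The class $u^{O(1/l)}\xi|_{\Gamma_{n'}}$ is defined over $K_{N+(i+1)k}=K_{n'+m}$. This is clear for $i=0$. For $i\geq1$, apply the last assertion of Lemma \ref{lem:HS} with $N_q=\Gamma_{N+qk}$, using the proposition in degrees $1,\dots,i-1$. Then use the proposition in degree $0$ to map $(\gr K_\infty)^{N_i}$ into $\gr K_{N+(i+1)k}$. Restricting to $U$ and applying Lemma \ref{lem:etale}, we find that $u^{O(1/l)}\xi|_U$ comes from $H^i(A,\gr E)$.

Let $R$ be the product, over $j\in S$, of the operators $R_k$ attached to $E/E^{g_j}$. Its image is $K_{a+k1_S}\subset K_{n'+2k}$. By Lemma \ref{lem:tate}(ii) and telescoping,
\[
1-R=\sum_{j\in S}(g_j-1)Q'_j ,
\]
where $R$ and the $Q'_j\in\Q[A]$ have loss $\leq\eps$ for some $\eps=O(2^{-k})$. Since $A$ is abelian, $g_j-1$ induces zero on $H^i(A,\gr E)$. So $u^\eps=R_\eps$ on this group. It follows that $u^{O(1/l)}\xi|_U$ comes from $H^i(U,\gr K_{n'+2k})$.

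For $i=0$ this class is trivial at level $n'+2k$. For $i\geq1$, its restriction to $\Gamma_{n'+2k}$ comes from $H^i(\Gamma_{n'+2k},\F_p)\otimes_{\F_p}\gr K_{n'+2k}$, so it vanishes on $\Gamma_{n'+2k+1}$. As $n'+2k+1\leq n+9l/10$, the claim follows.
\end{proof}

\subsection{The computation in one layer}

\begin{prop}\label{prop:key}
Let $\eps>0$. There are $\mu\in(0,1)$ and $k\geq1$, depending only on $p,d,\eps$, such that the following holds for all large $n$. Let $U=\Gamma_{n\one+k1_S}$, with $S$ as in Proposition \ref{prop:split}. Put $\lambda_j=\mu$ for $j\in S$ and $\lambda_j=1$ otherwise. Then $[U,U]\subset U^{p^{m(\lambda)}}$, and
\[
u^\eps H^i(U,\gr K_\infty\otimes_\Lambda W_\lambda)=0\qquad(i\geq1).
\]
\end{prop}

\begin{proof}
Choose $l\geq2$ with $2d\theta_l\leq\eps/2$, and $\mu$ with $\theta_{l+1}<\mu<\theta_l$. Take $k\geq l$ so large that $p^k\mu\geq1$ and
\begin{equation}\label{eq:gap}
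\theta_{l+1}+(p^2+1)\eta<\mu<\theta_l(1-p^2\eta).
\end{equation}
Put $m=(d+3)k$, and work in the layer $(n,k,m)$ with $n>k+m$. The condition on commutators holds for large $n$, because $[U,U]\subset\Gamma_{2n}\subset U^{p^{n-k}}$. We may assume $i\leq d$. Let $\xi$ be a class.

The $g_j$ with $j\notin S$ act trivially on $W_\lambda$, and so does $U^{p^k}\supset\Gamma_{n+2k}$. Apply Proposition \ref{prop:uniform} and Lemma \ref{lem:HS} with $N_q=\Gamma_{n+(q+2)k}$. They show that $u^{O(1/k)}\xi$ is defined over $K_{n+m}\subset E'$. By Lemma \ref{lem:etale}, $u^{O(1/k)}\xi$ comes from $H^i(A,Y)$, where $Y=\gr E\otimes W_\lambda$.

The map $U\to A$ factors through $A'=(\Z/p^{m+1})^S$. Compute the cohomology of $A$ and $A'$ by the tensor products of the periodic resolutions of their cyclic factors. Both complexes have a copy of $Y$ in each multidegree $q\in\N^S$, and the differentials are alternately $g_j^{-1}-1$ and the norm. Inflation is multiplication by $\prod_jp^{\lfloor q_j/2\rfloor}$. As $pY=0$, the norms for $A'$ vanish. Hence the multidegrees in $\{0,1\}^S$ form a direct summand of the complex for $A'$, which contains the image of inflation. This summand is the Koszul complex of the operators $g_j^{-1}-1$, $j\in S$, on $Y$. It suffices to show that its cohomology in positive degrees is killed by $u^{2d\mu}$. Indeed, then $u^{O(1/k)+2d\mu}\xi=0$, and we take $k$ large.

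We have $Y=\gr P$, where $P$ is the complete valued module of families $(f_\nu)_{\nu\in\N^d}$ in $E$ with $v(f_\nu)-\lambda\cdot\nu\to\infty$. Fix $j\in S$. Let $g=g_j$, $T=g-1$, $R=R_l$ and $Q=Q_l$ act on $P$ through the coefficients, where $R_l$ and $Q_l$ are attached to $E/E^{g_j}$. Define shifts by $(\Sigma f)_\nu=f_{\nu+1_j}$ and $(\Sigma^*f)_\nu=f_{\nu-1_j}$, the latter being zero if $\nu_j=0$. Then $\Sigma\Sigma^*=1$, the operator $\Sigma$ raises $v_\lambda$ by at least $\mu$, and $\Sigma^*$ has loss $\mu$. The $j$-th Koszul operator is induced by
\[
\Delta_j=g^{-1}(1+\Sigma)-1=(\Sigma-T)g^{-1}.
\]
By \eqref{eq:gap} and Lemma \ref{lem:tate}, both series in
\[
h_j=g\Bigl(\Sigma^*\sum_{q\geq0}(T\Sigma^*)^qR-Q\sum_{q\geq0}(\Sigma Q)^q\Bigr)
\]
converge, and $h_j$ has loss $\leq\mu+\eta\leq2\mu$. We have $\Delta_jh_j=R+(1-R)=1$. Moreover $h_j$ commutes with $\Delta_{j'}$ and $h_{j'}$ for $j'\neq j$.

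On $Y$ this gives $\Delta_j(h_j)_{2\mu}=u^{2\mu}$. So the cokernel of $\Delta_j$ is killed by $u^{2\mu}$, and its kernel is stable under the operators indexed by $j'\neq j$. Let $\mathrm{Kos}'$ denote the Koszul complex for $S\setminus\{j\}$. We have exact sequences
\[
H^i(\mathrm{Kos}'(\ker\Delta_j))\to H^i(\mathrm{Kos}(Y))\to H^{i-1}(\mathrm{Kos}'(\operatorname{coker}\Delta_j)).
\]
By induction on $|S|$, the middle term is killed by $u^{2\mu|S|}$ for $i\geq1$.
\end{proof}

\subsection{Proof of Theorem C}
We no longer assume $\zeta_{p^2}\in K$, but we assume that $\Kh$ is perfectoid. Put $K'_\infty=K_\infty(\zeta_{p^2})$. By its choice, $\Gamma_0$ is identified with an open subgroup of $\Gal(K'_\infty/K(\zeta_{p^2}))$. Apply Proposition \ref{prop:key} to this extension with $\eps=1/4$, obtaining $k$ and $\mu$, and $U$ and $\lambda$ for each large $n$.

A finite extension of a perfectoid field is perfectoid \cite[Theorem 3.7]{Sch}. By Lemma \ref{lem:perf} there is $\alpha\in K'_\infty$ of trace $1$ over $K_\infty$ with $v(\alpha)\geq-1/4$. For large $n$ it is fixed by $\Gamma_n$. Using the map $x\mapsto\Tr(\alpha x)$, we see that multiplication by $u^{1/4}$ on $\gr K_\infty$ factors $\Gamma_n$-equivariantly through $\gr K'_\infty$. So there is $n_0$ such that
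\[
u^{1/2}H^i(U,\gr K_\infty\otimes W_\lambda)=0\qquad(i\geq1,\ n\geq n_0).
\]
Let $M$ be as in the theorem. By Lemmas \ref{lem:mahler} and \ref{lem:deform}, every cocycle $z$ of positive degree of $U$ in $\CC^\lambda(U,M)$ equals $\partial y$ with $v_\lambda(y)\geq v_\lambda(z)-1/2$. Choose $l$ with $p^l\mu\geq s$, and put $h=k+l$.

The hypotheses on $M$ persist when $n$ is increased. Given $n'$, take $n>n'$. By Lemma \ref{lem:cofinal}, the transition map from level $n'$ to level $n+h$ in the definition of $\mathrm{R}^i_{\la}(M)$ factors through $H^i(U,\CC^\lambda(U,M))=0$. This proves (i).

For (ii), view $x$ as a constant function on $U$. Its coboundary has valuation $t\geq\inf_{g\in\Gamma_n}v(gx-x)$. So there is $y\in\CC^\lambda(U,M)$ with $v_\lambda(y)\geq t-1/2$ such that $x-y$ is $U$-invariant. An invariant function is the orbit map of its value at $1$. Hence $x'=x-y(1)$ is $\Gamma_{n+h}$-analytic by Lemma \ref{lem:cofinal}, and $v(x-x')\geq v_\lambda(y)$. \qed

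\section{Descent on the curve}

In this section $F=\Kh$ is perfectoid. We compute $\gr$ for the rings of functions on $\X$ and deduce Theorem A.

\subsection{Annuli}
Let $I=[r,s]$ with $0<r\leq s$ rational. The ring $\tB_I$ is the completion of the ring of series $\sum_{k\gg-\infty}p^k[x_k]$, with $(x_k)$ bounded in $F^\flat$, for the submultiplicative valuation
\[
v_I\Bigl(\sum p^k[x_k]\Bigr)=\min_k\,(v(x_k)+w_k),\qquad w_k=\min(kr,ks).
\]
It is the ring of functions on an affinoid annulus $\Y_I$ in the covering $\Y$ of $\X=\Y/\varphi^\Z$. It is a principal ideal domain, and vector bundles on $\Y_I$ correspond to finite free $\tB_I$-modules (\cite[Th\'eor\`eme 3.5.1]{FF}, \cite[Proposition 3.1]{Por22}). Frobenius identifies $\tB_I$ with $\tB_{pI}$. The annuli for $I=[1,3/2]$ and $I=[3/2,p]$ map isomorphically to $\Gamma$-stable open subsets which cover $\X$.

\begin{lem}\label{lem:grB}
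If $r\geq1$, then $\gr\tB_I\cong\bigoplus_{k\in\Z}\gr K_\infty$ as $\Lambda[\Gamma]$-modules.
\end{lem}

\begin{proof}
The map $x\mapsto x^\sharp$ is multiplicative and identifies the value groups of $F^\flat$ and $F$. It induces a surjective ring map $\OO_{F^\flat}\to\OO_F/p$. Hence it gives $\gr F^\flat\cong\gr F=\gr K_\infty$.

If $v(x)\leq v(y)$, then $[x+y]-[x]-[y]\in p[x]W(\OO_{F^\flat})$. Since $w_{k+1}\geq w_k+1$, the map $x\mapsto p^k[x]$ induces an additive map $\gr F^\flat\to\gr\tB_I$, from degree $t$ to degree $t+w_k$. It is $\Lambda[\Gamma]$-linear. The formula for $v_I$ shows that the sum of these maps over $k$ is bijective.
\end{proof}

\begin{thm}\label{thm:basis}
Let $r\geq1$, and let $n_0$ and $h$ be as in Theorem C. Let $M$ be a finite free $\tB_I$-module with a continuous semilinear action of $\Gamma$. Then $\mathrm{R}^i_{\la}(M)=0$ for $i\geq1$. If $n\geq n_0$ and $v_I(\Mat(g)-1)\geq1$ for all $g\in\Gamma_n$ in some basis, then $M$ has a basis of $\Gamma_{n+h}$-analytic vectors.
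\end{thm}

\begin{proof}
Fix a basis $(e_j)$, and give $M$ the minimum of the valuations of the coordinates. Then $v(x)+1\leq v(px)\leq v(x)+s$. The condition on $\Mat(g)$ holds for all large $n$, by continuity. It implies that $\Gamma_n$ preserves $v$, and that $\gr M$ is a sum of copies of $\gr\tB_I$ as a $\Lambda[\Gamma_n]$-module. By Lemma \ref{lem:grB}, Theorem C applies. It gives the vanishing, and $\Gamma_{n+h}$-analytic vectors $e'_j$ with $v(e'_j-e_j)\geq1/2$. These form a basis.
\end{proof}

\begin{rem}
The theorem holds, with the same $n_0$ and $h$, for finite free modules over $\tB_I\widehat\otimes_{\Q_p}\mathcal A$, where $\mathcal A$ is any Banach $\Q_p$-algebra with trivial action. Indeed, a topological $\Z_p$-basis of a ring of definition of $\mathcal A$ identifies this ring with a completed direct sum of copies of $\tB_I$. The resulting valuation is submultiplicative, and the proof is unchanged.
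\end{rem}

\subsection{Proof of Theorem A}
We use the definitions of \cite[\S4]{Por22}. An affinoid open $Z\subset\X$ is stable under an open subgroup of $\Gamma$, and $\tE^{\la}(Z)=\tE(Z)^{\la}$. A locally analytic vector bundle is a locally finite free $\OO_\X^{\la}$-module with a semilinear action of $\Gamma$, whose matrix in a local basis is a locally analytic function near $1\in\Gamma$. This is the form in which the continuity condition is used in \cite[Example 4.5]{Por22}.

Recall \cite[Proposition 2.3]{BC}: if a semilinear representation $M$ over a Banach ring $B$ has a basis $(e_j)$ in which $g\mapsto\Mat(g)$ is locally analytic, then $M^{\la}=\bigoplus B^{\la}e_j$. Any basis of locally analytic vectors has this property.

Let $\tE$ be an equivariant bundle. By Theorem \ref{thm:basis}, it has a basis of locally analytic sections on each of the two annuli covering $\X$. This basis remains locally analytic on every affinoid open of the annulus. So it is a basis of the sheaf $\tE^{\la}$ over $\OO_\X^{\la}$ there. Hence $\tE^{\la}$ is a locally analytic vector bundle, and $\OO_\X\otimes_{\OO_\X^{\la}}\tE^{\la}\to\tE$ is an isomorphism. Conversely, if $\mathcal E$ is a locally analytic vector bundle, the result just recalled shows that $\mathcal E\to(\OO_\X\otimes_{\OO_\X^{\la}}\mathcal E)^{\la}$ is an isomorphism.

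Finally, the vanishing of $\mathrm{R}^i_{\la}$ on an arbitrary $\Y_I$ reduces by Frobenius to the case $r\geq1$, which is in Theorem \ref{thm:basis}. \qed

\section{Failure of descent}

In this section we prove Theorem B.

\subsection{Extensions which are not perfectoid}

\begin{lem}\label{lem:Zp}
Let $E_\infty/E_0$ be a $\Z_p$-extension with generator $\gamma$, and suppose $\zeta_{p^2}\in E_0$. If $\gamma z=z+1$ for some $z\in\widehat E_\infty$, then every $E_m/E_0$ has depth $0$.
\end{lem}

\begin{proof}
Suppose some $\dd_j$ is positive. By Proposition \ref{prop:cyclic}, the index $j_0$ of $E_m/E_0$ is bounded independently of $m$, and so is $\delta(E_m/E_0)$. The normalized trace then extends to a $\gamma$-invariant projection $R:\widehat E_\infty\to\widehat E_0$. This gives $Rz=Rz+1$, which is absurd.
\end{proof}

\begin{lem}\label{lem:roots}
Suppose every $x\in E^\times$ has a $p$-th root in a finite Galois extension of $E$ of depth $0$. Then $\widehat E$ is perfectoid.
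\end{lem}

\begin{proof}
Let $y$ be such a root. Choose $\alpha$ of trace $1$ with $v(\alpha)\geq1/p-1/(p-1)$, and put $b=\Tr(\alpha y)\in E$. The conjugates of $y$ lie in $\mu_py$, so $v(b/y-1)\geq1/p$. Hence $b^p/x\equiv1$ modulo $p$. Thus the value group of $E$ is $p$-divisible and Frobenius is surjective on $\OO_E/p$.
\end{proof}

\begin{proof}[Proof of Theorem B(i)]
Suppose $\C\otimes V$ is spanned by $G_{K_\infty}$-invariants for every representation $V$ of $G_K$. We show that $\Kh$ is perfectoid. Put $E=K_\infty(\zeta_{p^2})$, let $x\in E^\times$, and put $K'=K(\zeta_{p^2},x)$. A representation $V$ of $G_{K'}$ is a direct summand of the restriction of its induction to $G_K$. So $\C\otimes V$ is spanned by $G_E$-invariants.

Apply this to the extension of $\Q_p$ by $\Q_p$ given by $\log\chi_{\mathrm{cyc}}$, and to the Kummer extension of $\Q_p$ by $\Q_p(1)$ given by $x$. We find that $\log\chi_{\mathrm{cyc}}$ is a coboundary in $\C$ on $G_E$. Likewise the Kummer character is a coboundary in $\C$ on $G_{E(\mu_{p^\infty})}$. Each of the extensions
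\[
E(\mu_{p^\infty})/E,\qquad E(\mu_{p^\infty},x^{1/p^\infty})/E(\mu_{p^\infty})
\]
is therefore either trivial or, by Ax's theorem, a $\Z_p$-extension to which Lemma \ref{lem:Zp} applies. An element of trace $1$ in $E(\mu_{p^\infty},x^{1/p})$ lies at a finite level. So the depth of $E(\mu_{p^n},x^{1/p})/E$ tends to $0$ as $n\to\infty$, and $\dd(E(x^{1/p})/E)=0$ by additivity.

By Lemma \ref{lem:roots}, $\widehat E$ is perfectoid. By Lemma \ref{lem:perf}, $\dd(E/K_\infty)=0$. Hence for $x\in K_\infty^\times$ the Galois extension $E(x^{1/p})/K_\infty$ has depth $0$. Lemma \ref{lem:roots} now shows that $\Kh$ is perfectoid.
\end{proof}

\subsection{Actions which are not Galois}
Choose real numbers $r_0>0$ and $1>t_0>t_1>\dots>1/2$ such that $1,r_0,t_0,t_1,\dots$ are linearly independent over $\Q$. Put $r_{i+1}=r_i+t_i$. Let $F$ be the completion of $\C_p[x_i^{\pm1/p^\infty}:i\geq0]$ for
\[
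v\Bigl(\sum_ac_ax^a\Bigr)=\min_a\Bigl(v(c_a)+\sum_ia_ir_i\Bigr),\qquad a\in\bigoplus_{i\geq0}\Z[1/p].
\]
Distinct monomials have distinct valuations modulo $\Q$. So every nonzero element has a unique dominant term, and $F$ is a field. It is perfectoid. Its tilt is given by the same construction over $\C_p^\flat$, with variables $X_i$ such that $(X^a)^\sharp=x^a$.

The formula $\gamma(X_i)=X_i+X_{i+1}$ defines an isometric $\C_p^\flat$-algebra endomorphism of $F^\flat$. We have $\gamma^{p^n}(X_i)=X_i+X_{i+p^n}$ and $r_i\to\infty$, so $\gamma^{p^n}\to1$ pointwise. Thus $\gamma$ generates a continuous action of $\Z_p$ on $F^\flat$, and by untilting over $\C_p$ also on $F$. Put $T=\gamma-1$.

For $q\in\Z[1/p]$, let $F_q$ be the closed span of the $x^a$ with $\sum a_i=q$. We have
\begin{equation}\label{eq:action}
\gamma(x^a)/x^a=\Bigl(\prod_i(1+X_{i+1}/X_i)^{a_i}\Bigr)^\sharp .
\end{equation}
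This lies in $F_0$, because $F_0$ is perfectoid and its tilt contains the $X_{i+1}/X_i$. So the projections $F\to F_q$ commute with $\gamma$.

\begin{lem}\label{lem:example}
Let $q=p^{-j}$ with $j\geq0$, and let $f\in F_q$ be nonzero. Then $v(Tf)\leq v(f)+q$, and $v(Tf)\not\equiv v(x_0^q)$ modulo $\Q$.
\end{lem}

\begin{proof}
For an exponent $a$ with $\sum a_i=q$, put $w(a)=\min_{a_i\neq0}p^{v(a_i)}t_i$. The minimum is attained at a unique index $i$. With $k=v(a_i)$, call $(i,k)$ the type of $a$. Some coordinate of $a$ has valuation $\leq-j$, so $w(a)<q\leq1$. Since $\sharp$ is additive modulo $p$, \eqref{eq:action} gives
\[
v(Tx^a)=v(x^a)+w(a)=v(x^{a'}),\qquad\text{where }x^{a'}=x^a(x_{i+1}/x_i)^{p^k}.
\]
Minimality and $t_{i+1}<t_i$ force $v(a_{i+1})>k$. It follows that $a'$ has type $(i+1,k)$. So $a'$ determines $a$. Also $x^{a'}\neq x_0^q$, whose exponent has type $(0,-j)$. Thus the terms of $Tf=\sum c_aTx^a$ have distinct valuations modulo $\Q$, none congruent to $v(x_0^q)$. In particular $v(Tf)=\min_a(v(c_ax^a)+w(a))$, and both assertions follow.
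\end{proof}

\begin{proof}[Proof of Theorem B(ii)]
The series $c=\sum_{n\in\Z}p^n[X_0^{1/p^n}]$ converges on $\Y(F)$, and $\varphi(c)=pc$. On $\OO_\Y e\oplus\OO_\Y e'$ put
\[
\varphi(e)=p^{-1}e,\quad\varphi(e')=e',\qquad\gamma(e)=e,\quad\gamma(e')=e'+ce .
\]
These operators commute. The action of $\gamma$ extends continuously to $\Z_p$, by $\gamma^t(e')=e'+\sum_{n\geq1}\binom tnT^{n-1}(c)e$. We obtain an equivariant bundle $\tE$ on $\X(F)$. Its fiber at $x_\infty$ is $Fe\oplus Fe'$, with $Te'=\theta(c)e$ and $\theta(c)=\sum_np^nx_0^{1/p^n}$.

Suppose $\tE$ is generated by $\tE^{\la}$. Then the fiber contains a locally analytic vector whose $e'$-coordinate is nonzero. This coordinate lies in $F^{\la}$, which is a field \cite[Lemme 2.5]{BC}. So there is a locally analytic vector of the form $e'+ye$. Applying $T$, we see that $z=\theta(c)+Ty$ is locally analytic. By Lemma \ref{lem:cofinal} and the binomial formula, or by Amice's theorem \cite{Ami}, we have $v(T^nz)\geq\kappa n-\kappa'$ for all $n$, for some constants $\kappa>0$ and $\kappa'$.

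The same bound holds for the component of $z$ in $F_q$. If $q=p^{-j}<\kappa$, the first assertion of Lemma \ref{lem:example} forces this component to vanish. Then $p^jx_0^q\in T(F_q)$, which contradicts the second assertion.
\end{proof}

We close with a variant that we have not been able to settle.

\begin{question}
Let $H\subset\Gamma$ be a closed subgroup, not necessarily normal, such that the completion of $K_\infty^H$ is perfectoid. Can the bases of Theorem \ref{thm:basis} be chosen to be locally analytic and fixed by $H$?
\end{question}

\end{document}
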